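\documentclass[a4paper,twoside]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,enumitem,hyperref}
\setlist[enumerate]{label=\textit{(\roman*)},ref=(\roman*)}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{- Theorem}[section]
\newtheorem{prop}[thm]{- Proposition}
\newtheorem{cor}[thm]{- Corollary}
\newtheorem{lemma}[thm]{- Lemma}
\newtheorem{dfn}[thm]{- Definition}
\newtheorem{oss}[thm]{- Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\R^d}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\Hd}{\mathscr{H}^{d-1}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\wto}{\rightharpoonup}
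\newcommand{\br}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{On the asymptotic behaviour of anisotropic multiphase thresholding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the thresholding scheme associated with a smooth, strictly convex norm $\phi$ on $\Rd$. It is a time discretisation of the gradient flow of a rescaled nonlocal perimeter of partitions. Its kernel has Fourier transform $e^{-\phi^2}$ and in general changes sign; the Euclidean norm gives the algorithm of Merriman, Bence and Osher.

We first prove a flatness property: a limit of rescaled nonlocal interactions has a singular stress tensor only if it is the interaction across a hyperplane.

We then deduce that, in every dimension and for any number of phases, the scheme subconverges to an anisotropic Brakke flow. The multiplicities are finite sums of surface tensions, and the phases are transported by the flow. Convergence of the energies is not assumed.
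\end{abstract}

\tableofcontents

\section{Introduction}

A polycrystal may be pictured as a partition of space into grains, whose boundaries move so as to lower their energy as fast as possible. Let $\chi=(\chi_1,\dots,\chi_N)$ be the characteristic functions of a Caccioppoli partition of the torus $\T=\Rd/\mathbb{Z}^d$, $d\ge2$, and let $\Sigma_{ij}$ be the common reduced boundary of the phases $i$ and $j$, with normal $\nu_{ij}$. A standard choice for the energy is
\begin{equation}\label{eq:sharp}
\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\phi(\nu_{ij})\de\Hd,
\end{equation}
where the numbers $\sigma_{ij}$ are surface tensions and the norm $\phi$ accounts for anisotropy. The corresponding gradient flow is multiphase anisotropic mean curvature flow.

Thresholding is a very simple way of computing this evolution. Fix a time step $h=\eps^2\le1$ and put
\[
\widehat K(\eta)\coloneqq e^{-\phi(\eta)^2},\qquad K_\eps(z)\coloneqq\frac1{\eps^d}K\Big(\frac z\eps\Big).
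\]
Given the partition $\chi^l$, one obtains $\chi^{l+1}$ by assigning each point $x$ to a phase $i$ that minimises
\begin{equation}\label{eq:scheme}
\sum_j\sigma_{ij}\,K_\eps*\chi^l_j(x);
\end{equation}
ties are broken in any measurable way. For the Euclidean norm this is the scheme of Merriman, Bence and Osher \cite{MBO}, as extended to unequal tensions by Esedo\u{g}lu and Otto \cite{EO}. The anisotropic kernel was proposed by Bonnetier, Bretin and Chambolle \cite{BBC}, who proved consistency for two phases.

When there are two phases and the kernel is nonnegative, a comparison principle yields convergence to the viscosity solution \cite{BG,Ev,IPS}. That principle is lost when $N\ge3$. It is also lost when $\phi^2$ is not a quadratic form, because $K$ then changes sign; in fact, for $d\ge3$ many norms cannot be generated by any nonnegative kernel \cite{EE}. What survives is the variational structure found in \cite{EO}: \eqref{eq:scheme} is a minimising movement for a rescaled nonlocal perimeter. On this basis Laux and Otto showed that the isotropic multiphase scheme converges to a distributional solution \cite{LO1} and to a Brakke flow \cite{LO2}, \emph{provided} the time integrals of the nonlocal perimeters converge to that of \eqref{eq:sharp}. Fuchs and Laux \cite{FL} verified this hypothesis for two phases and mean convex data.

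The problem we address is to obtain a convergence theorem with no such hypothesis, as Ilmanen \cite{Ilm} did for the scalar isotropic Allen--Cahn equation. Unconditional results are available for other approximations. Isotropic multiphase flows are constructed in \cite{KT,ST}, and by Laux and Takasao \cite{LT} through a specially designed Allen--Cahn system; see also \cite{DGS} for flat flows and \cite{ADMS} for anisotropic elliptic regularisation. Here we solve the problem for the scheme \eqref{eq:scheme}, for all $d$, all $N$ and all smooth strictly convex norms.

The notion of solution is an anisotropic version of the ones in \cite{Bra,ST}. Let $\cS$ be the set of finite sums of the $\sigma_{ij}$, repetitions allowed; it is a closed discrete subset of $[0,+\infty)$. We call \emph{quantised interface} a finite measure $\gamma=\theta\,\Hd\llcorner M$, where $M$ is countably $(d-1)$-rectifiable with unit normal $\nu$ and $\theta\in\cS\setminus\{0\}$. We say that $\gamma$ has \emph{curvature} $H\in L^2(\gamma;\Rd)$ if $H$ is parallel to $\nu$ and, for all smooth vector fields $X$,
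\begin{equation}\label{eq:H}
\int A(\nu):\nabla X\de\gamma=-\int H\cdot X\de\gamma,\qquad A(\nu)\coloneqq\phi(\nu)I-\nu\otimes\nabla\phi(\nu).
\end{equation}
This identity contains the balance of forces at junctions.

\begin{dfn}\label{dfn:flow}
A family of partitions $\chi(t)$ and of positive measures $\mu_t$ on $\T$, $t\ge0$, is a \emph{multiphase $\phi$-Brakke flow} starting from the Caccioppoli partition $\chi^0$ if
\begin{enumerate}
\item\label{f1} $t\mapsto\chi(t)$ is continuous in $L^1$, $\chi(0)=\chi^0$ and $\mu_0=\sum_{i<j}\sigma_{ij}\phi(\nu_{ij})\Hd\llcorner\Sigma_{ij}(0)$;
\item\label{f2} for a.e.\ $t$, $\chi(t)$ is a Caccioppoli partition and $\mu_t=\phi(\nu)\gamma_t$, where $\gamma_t$ is a quantised interface with curvature $H(\cdot,t)$ and $\gamma_t\ge\sum_{i<j}\sigma_{ij}\Hd\llcorner\Sigma_{ij}(t)$; moreover $H\in L^2(\mu_t\de t)$;
\item\label{f3} for all $0\le t_1<t_2$ and all nonnegative $\zeta\in C^1(\T\times[0,+\infty))$,
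\begin{equation}\label{eq:brakke}
\int\zeta\de\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(\partial_t\zeta-\zeta|H|^2+(H\cdot\nu)\nabla\phi(\nu)\cdot\nabla\zeta\Big)\de\mu_t\de t;
\end{equation}
\item\label{f4} each $\chi_i$ belongs to $\mathrm{BV}_{\rm loc}(\T\times(0,+\infty))$ and $\partial_t\chi_i+\phi(\nu)H\cdot\nabla\chi_i=0$.
\end{enumerate}
\end{dfn}

Our main result, Theorem \ref{stm:main}, states that the scheme subconverges to such a flow.

The starting point is the analysis of rescaled nonlocal perimeters by Berendsen and Pagliari \cite{BP}, which builds on \cite{AB,FM}. There, the triangle inequality for increments bounds the interaction with kernel $G*G$ by the one with kernel $G$, and this gives compactness. The limit energy is then identified by blowing up the energy measures and by a flatness result for minimisers. We follow the same plan for configurations that are only approximately \emph{critical}. Their energy may concentrate away from the limit partition, so the flatness result and the existence of blow-ups need new arguments.

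In Section \ref{sec:over} we describe one step of the scheme and we prove the flatness result, Proposition \ref{stm:flat}. It rests on writing the normal stress as an average of defects in the triangle inequality along a single line, plus a term that is nonnegative in Fourier variables.

Section \ref{sec:conv} contains the convergence proof. We have no monotonicity formula at our disposal, but flatness shows that averaged stress tensors have rank at least $d-1$. In Subsection \ref{ssec:dens} we turn this into a lower density bound by running the heat flow. The idea of extracting a bound on the Fisher information along this flow from a divergence constraint comes from the work of De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR} on the anisotropic Michael--Simon inequality (on which see also \cite{FT}). Multiplicities are computed in Subsection \ref{ssec:quant} and the law of motion is derived in Subsection \ref{ssec:time}.

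We end this introduction with some notation and three known facts. Functions on $\T$ are regarded as periodic functions on $\Rd$. Unless otherwise stated, integrals in $x$ are over $\T$, while integrals in $y$ and $z$ and convolutions are over $\Rd$. We put $\br z=(1+|z|^2)^{1/2}$, $\widehat G(\eta)=\int G(z)e^{-iz\cdot\eta}\de z$, $G_r=r^{-d}G(\cdot/r)$ for a kernel $G$, and $\partial_Xu=\sum_aX_a\partial_au$. For a matrix field $S$ we write $S:\nabla X=\sum S_{ab}\partial_bX_a$ and $(\dv S)_a=\sum_b\partial_bS_{ab}$. The arrow $\wto$ denotes weak-$*$ convergence of measures. The constants $c,C>0$ never depend on $\eps$.

\begin{thm}[{\cite[Proposition 3.1]{ADHR}}]\label{stm:adhr}
Let $S$ be a $d\times d$ matrix-valued Radon measure such that $\dv S$ is a Radon measure and $\mathrm{d}S/\mathrm{d}|S|$ has rank at least $d-1$ at $|S|$-a.e.\ point. Then the restriction of $|S|$ to the set where its upper $(d-1)$-density is positive has the form $\theta\,\Hd\llcorner M$, with $M$ countably $(d-1)$-rectifiable.
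\end{thm}

\begin{lemma}\label{stm:tangent}
Let $Z$ be an $\R^n$-valued Radon measure on an open subset of $\R^n$, with $\dv Z$ a Radon measure, and let $M$ be countably $(n-1)$-rectifiable. Then the density of $Z$ with respect to $\mathscr H^{n-1}\llcorner M$ is a.e.\ tangent to $M$.
\end{lemma}

Indeed, we may assume that $M$ has finite measure. At a.e.\ $x\in M$ we have $|\dv Z|(B(x,r))=O(r^{n-1})$, so the blow-up of $Z$, which is its density times the area measure of the tangent plane, is divergence free.

Finally, if $w=\sum p_i\chi_i$ for a Caccioppoli partition $\chi$ and some vectors $p_i$, one-dimensional slicing \cite{AFP} shows that, as $r\to0^+$,
\begin{equation}\label{eq:slice}
\frac1r|w(\cdot+rz)-w|^2\wto\sum_{i<j}|p_i-p_j|^2|z\cdot\nu_{ij}|\,\Hd\llcorner\Sigma_{ij},
\end{equation}
and that the left-hand side has mass at most $C|z|\,|\mathrm Dw|(\T)$.

\section{An overview of thresholding energies}\label{sec:over}

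\subsection{The nonlocal perimeter associated with a norm}

Throughout the paper we assume that
\begin{description}
\item[C1] $\sigma_{ij}=|p_i-p_j|^2$ for distinct points $p_1,\dots,p_N$ of a Euclidean space, and $\sigma_{ij}\le\sigma_{ik}+\sigma_{kj}$ for all $i,j,k$;
\item[C2] $\phi$ is a norm on $\Rd$, of class $C^\infty$ away from the origin, whose unit ball is strictly convex.
\end{description}
The points $p_i$ exist when $\sigma$ is conditionally negative semidefinite. Thus \textbf{C1} covers the tensions allowed in \cite{LO1,LO2}, and equal tensions in particular.

We identify a partition with the map $w=\sum p_i\chi_i$, which takes values in $\cP\coloneqq\{p_1,\dots,p_N\}$. Define the real kernels $k$ and $\kappa$ by $\widehat k=e^{-\phi^2/2}$ and $\widehat\kappa=i\phi\nabla\phi\,\widehat k$, and set
\[
Pw\coloneqq K_\eps*w,\qquad u\coloneqq Qw\coloneqq k_\eps*w,\qquad \cD u\coloneqq\eps^{-1}\kappa_\eps*w.
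\]
Thus $P=Q^2$, and $\cD$ is the operator with symbol $i\phi\nabla\phi$. Since $\int K=1$, the rule \eqref{eq:scheme} says that $w^{l+1}(x)$ is a point of $\cP$ nearest to $Pw^l(x)$.

Near the origin, the derivatives of order $a$ of $\widehat K-1$ and $\widehat k-1$ are $O(|\eta|^{2-a})$, and those of $\widehat\kappa$ are $O(|\eta|^{1-a})$. The usual dyadic decomposition then gives
\begin{equation}\label{eq:decay}
\br z^{a}\big(|\nabla^aK|+|\nabla^ak|\big)\le C_aJ,\qquad|\kappa|\le C\br zJ,\qquad\text{where }J(z)\coloneqq\br z^{-d-2}.
\end{equation}
The image of $K\de z$ under $z\mapsto z\cdot\nu$ is a centred Gaussian of variance $2\phi(\nu)^2$. Hence
\begin{equation}\label{eq:phi}
c_0\int K(z)|z\cdot\nu|\de z=\phi(\nu)\quad\text{for all }\nu\in\Rd,\qquad c_0\coloneqq\frac{\sqrt\pi}2.
\end{equation}

Our basic objects are the \emph{interaction densities}
\[
n_z(x)\coloneqq\frac1\eps|w(x+\eps z)-w(x)|^2,\qquad\bar n\coloneqq\int_{B(0,1)}n_z\de z.
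\]
By \textbf{C1} they satisfy
\begin{equation}\label{eq:tri}
n_{y+z}(x)\le n_y(x)+n_z(x+\eps y),\qquad n_{-z}(x)=n_z(x-\eps z).
\end{equation}
Since $|p_i-p_j|\le C|p_i-p_j|^2$, we also have
\begin{equation}\label{eq:w-u}
|w-Qw|+|w-Pw|\le C\eps\int J(z)n_z\de z.
\end{equation}
The \emph{energy density} is $e\coloneqq\sqrt\pi\,\eps^{-1}(|w|^2-|u|^2)$, and its integral is the rescaled nonlocal perimeter
\[
E(w)\coloneqq\int e\de x=c_0\iint K(z)n_z\de z\de x=\frac{\sqrt\pi}\eps\sum_{i<j}\sigma_{ij}\int\chi_i\,K_\eps*\chi_j\de x.
\]
Because $K$ decays slowly, we take local averages with the probability density $\rho(x)\coloneqq c\br x^{-d-1/2}$. It satisfies $|\nabla\rho|\le C\rho$ and $\rho(x+y)\ge c\rho(x)\rho(y)$. Splitting the convolution at $|y|=|x|/2$, one also checks that
\begin{equation}\label{eq:rho}
\rho_r*\rho_\ell\le C\rho_\ell\qquad\text{for }0<r\le\ell.
\end{equation}

\begin{lemma}\label{stm:avg}
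\begin{enumerate}
\item\label{a1} Let $w\colon\Rd\to\cP$ be measurable, not necessarily periodic, and let $\ell\ge\eps$. Then $\rho_\ell*n_z\le C\rho_\ell*\bar n$ for $|z|\le1$ and, for all $R\ge0$ and $a\in[0,1]$,
\begin{equation}\label{eq:tail}
\int_{\{|z|\ge R\}}J(z)\,\rho_\ell*n_z(x-a\eps z)\de z\le C\br R^{-1/2}\rho_\ell*\bar n(x).
\end{equation}
\item\label{a2} If $w$ is periodic, then $\int n_z\de x\le C\br zE(w)$ and $\int\big(|e|+\eps|\nabla u|^2+\eps|\cD u|^2\big)\de x\le CE(w)$.
\item\label{a3} If $\eps\to0$ and $E(w)$ stays bounded, then $e-c_0\int K(z)n_z\de z\wto0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A translation of length at most $\eps$ changes $\rho_\ell$ by a bounded factor. For $|z|\le1$, average the inequality $n_z\le n_y+n_{z-y}(\cdot+\eps y)$ over $y\in B(z/2,1/2)$; this gives $\rho_\ell*n_z\le Cm$, where $m\coloneqq\rho_\ell*\bar n$. Cutting a general $z$ into $\lceil|z|\rceil$ equal pieces, we obtain
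\[
\rho_\ell*n_z(x-a\eps z)\le C\br z\int_{-1}^1m(x+s\eps z)\de s.
\]
As $\br zJ(z)\le C\br R^{-1/2}\rho(z)$ for $|z|\ge R$, \eqref{eq:tail} follows from \eqref{eq:rho}.

Integrating the last display we get $\int n_z\le C\br z\int\bar n$. The Fourier multipliers of the quadratic forms $\int\bar n$ and $E$ are both comparable with $\eps^{-1}\min\{1,\eps^2|\eta|^2\}$, which also bounds those of $\eps\int|\nabla u|^2$ and $\eps\int|\cD u|^2$ up to a constant. The estimate for $|e|$ comes from \eqref{eq:w-u}.

Lastly, $Q\zeta-\zeta=O(h)$ for smooth $\zeta$. Therefore in \ref{a3} we may replace $e$ by
\[
\frac{\sqrt\pi}\eps\big(Q|w|^2-|u|^2\big)=c_0\iint k(y)k(z)\,n_{z-y}(\cdot+\eps y)\de y\de z.
\]
After testing with $\zeta$, the translation by $\eps y$ can be dropped by \ref{a2} and dominated convergence. It remains to recall that $k*k=K$.
\end{proof}

\subsection{First variation and energy balance in one step}

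We call \emph{step} a pair $(w^-,w)$ in which $w$ is obtained from $w^-$ by \eqref{eq:scheme}. Quantities built from $w^-$ carry a minus sign as a superscript. We put
\[
V\coloneqq\frac{u-u^-}h,\quad q\coloneqq2\sqrt\pi\,\eps|V|^2,\quad D\coloneqq\int q\de x,\quad g\coloneqq\frac{2\sqrt\pi}{\eps h}\Big(|w^--Pw^-|^2-|w-Pw^-|^2\Big)\ge0.
\]
As observed in \cite{EO}, for every $\tilde w\colon\T\to\cP$,
\begin{equation}\label{eq:mm}
\frac{\sqrt\pi}\eps\int|\tilde w-Pw^-|^2=E(\tilde w)+\frac{\sqrt\pi}\eps\int|Q\tilde w-u^-|^2+\text{a term independent of }\tilde w.
\end{equation}
Hence $w$ minimises the right-hand side, and
\begin{equation}\label{eq:diss}
E(w^-)-E(w)=\frac h2\int(q+g)\de x.
\end{equation}
In the manner of Irving and Kirkwood \cite{IK}, we define the \emph{stress tensor}
\begin{equation}\label{eq:S}
S(x)\coloneqq c_0\int\Big(2K(z)n_z(x)I+\nabla K(z)\otimes z\int_0^1n_z(x-a\eps z)\de a\Big)\de z.
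\end{equation}
The next two lemmas adapt to our kernel computations made in \cite{LO1,LO2} for the Gaussian.

\begin{lemma}[First variation]\label{stm:var}
Let $(w^-,w)$ be a step and $f(x)\coloneqq\int J(z)\sqrt{n_z(x)q(x+\eps z)}\de z$. For every smooth vector field $X$ on $\T$,
\begin{gather}
\Big|\int S:\nabla X\Big|\le C\int\big(|X|+\eps|\nabla X|\big)f,\qquad\int f\le C\sqrt{E(w)D},\label{eq:force}\\
\Big|\int S:\nabla X-2\sqrt\pi\,\eps\int V\cdot\partial_Xu\Big|\le C_X\sqrt{\eps D}.\label{eq:EL}
\end{gather}
Moreover, if $\eps$ is small depending on $X$,
\begin{align}
\int_{\supp X}q&\ge-2\int S:\nabla X-2\sqrt\pi\,\eps\int|\partial_Xu|^2-C_X\sqrt{\eps D},\label{eq:lowq}\\
\int_{\supp X}g&\ge-2\int S^-:\nabla X-2\sqrt\pi\,\eps\int|\partial_Xu^-|^2-C_X\sqrt\eps\,\big(1+E(w^-)\big).\label{eq:lowg}
\end{align}
\end{lemma}

\begin{proof}
Let $w_s\coloneqq w\circ(\mathrm{id}+sX)^{-1}$ and $j_s\coloneqq\det(I+s\nabla X)$. A change of variables gives
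\[
E(w_s)=c_0\iint K\Big(z+s\frac{X(x+\eps z)-X(x)}\eps\Big)j_s(x)j_s(x+\eps z)\,n_z(x)\de z\de x.
\]
For small $s$, the second derivative in $s$ of the integrand is bounded by $C_XJn_z$, thanks to \eqref{eq:decay}. Therefore
\begin{equation}\label{eq:taylor}
E(w_s)=E(w)+s\int S:\nabla X+O\big(s^2E(w)\big).
\end{equation}
Similarly, $Qw_s(x)=\int k_\eps(x-y-sX(y))j_s(y)w(y)\de y$. Its derivative at $s=0$ is $-W(x)$, where
\[
W(x)\coloneqq\int\Big(\nabla k_\eps(x-y)\cdot X(y)-k_\eps(x-y)\dv X(y)\Big)\big(w(y)-w(x)\big)\de y;
\]
we could subtract $w(x)$ because the first factor is a divergence in $y$. Freezing $X$ at $x$ shows that $W=\partial_Xu+O(1)$. The second derivative of $Qw_s$ is $O(\eps^{-2})$, so that
\begin{equation}\label{eq:Qtaylor}
Qw_s-u=-h\big(\partial_Xu+O(1)\big)\qquad\text{for }s=h.
\end{equation}

By the minimality of $w$ in \eqref{eq:mm}, $\int S:\nabla X=2\sqrt\pi\,\eps\int V\cdot W$. This gives \eqref{eq:EL} and, by \eqref{eq:decay}, the first bound in \eqref{eq:force}. The second bound follows from the Cauchy--Schwarz inequality and Lemma \ref{stm:avg}\ref{a2}. Inequality \eqref{eq:lowq} follows from \eqref{eq:EL} and $|V+\partial_Xu|^2\ge0$.

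Finally, let $\tilde w\coloneqq w^-\circ(\mathrm{id}+hX)^{-1}$. We have $|w-Pw^-|\le|\tilde w-Pw^-|$ pointwise, and $\tilde w=w^-$ outside $\supp X$. Thus, by \eqref{eq:mm},
\[
\frac h2\int_{\supp X}g\ge E(w^-)-E(\tilde w)-\frac{\sqrt\pi}\eps\int|Q\tilde w-u^-|^2.
\]
We obtain \eqref{eq:lowg} by applying \eqref{eq:taylor} and \eqref{eq:Qtaylor} to $w^-$.
\end{proof}

\begin{lemma}[Local energy balance]\label{stm:bal}
For every step and every real trigonometric polynomial $\zeta$,
\begin{equation}\label{eq:bal}
\Big|\int\zeta\,\frac{e-e^-}h+\frac12\int\zeta(q+g)+2\sqrt\pi\,\eps\int V\cdot(\nabla\zeta\cdot\cD u)\Big|\le C_\zeta\,\eps^{1/4}(1+D).
\end{equation}
\end{lemma}

\begin{proof}
Expanding the squares, we find
\[
\int\zeta(e-e^-)=-\frac h2\int\zeta(q+g)+\frac{2\sqrt\pi}\eps\int(w-w^-)\cdot\big(\zeta Qu^--Q(\zeta u^-)\big).
\]
For a single mode $\zeta=e^{i\xi\cdot x}$, the commutator is the image under $Q$ of
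\[
\sum_\eta\big(e^{b(\eta)}-1\big)\widehat{u^-}(\eta)e^{i(\eta+\xi)\cdot x},\qquad b(\eta)\coloneqq\frac h2\big(\phi(\eta+\xi)^2-\phi(\eta)^2\big).
\]
The map $\phi\nabla\phi$ is Lipschitz, so $b(\eta)=h\,\xi\cdot\phi(\eta)\nabla\phi(\eta)+O(h)$. Also, $|e^b-1-b|\,e^{-h\phi^2/2}\le Ch$ uniformly in $\eta$. It follows that
\[
\zeta Qu^--Q(\zeta u^-)=hQ\big(-\nabla\zeta\cdot\cD u^-+r\big),\qquad\|r\|_{L^2}\le C_\zeta.
\]
Since $Q(w-w^-)=hV$, this proves \eqref{eq:bal} with $u^-$ in place of $u$ and with error $C_\zeta\sqrt{\eps D}$. By the Cauchy--Schwarz inequality in Fourier variables,
\[
\eps\|\cD(u-u^-)\|_{L^2}^2\le C\eps\|Q(w-w^-)\|_{L^2}\|\Delta Q(w-w^-)\|_{L^2}\le C\eps\|V\|_{L^2}\le C\sqrt{\eps D}.
\]
Hence replacing $u^-$ by $u$ costs at most $C_\zeta\,\eps^{1/4}D^{3/4}$.
\end{proof}

\subsection{Limiting interactions and flatness}

Let $\cF$ be the set of nonnegative even functions $F\in L^\infty_{\rm loc}(\Rd)$ such that
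\begin{equation}\label{eq:cone}
F(y+z)\le F(y)+F(z)\quad\text{for a.e. }(y,z),\qquad\iint G(y)G(z)F(z-y)\de y\de z\le0,
\end{equation}
the second inequality being required for all $G\in C_c(\Rd)$ with zero mean. This is a convex cone, closed under local weak-$*$ convergence. The argument of Lemma \ref{stm:avg} gives $F(z)\le C\br z\int_{B(0,1)}F$. Therefore $\cF_1\coloneqq\{F\in\cF:\int_{B(0,1)}F=1\}$ is compact.

The cone contains the limits of averaged interactions. Indeed, besides \eqref{eq:tri}, we have
\begin{equation}\label{eq:polar}
\iint G(y)G(z)\,n_{z-y}(x+\eps y)\de y\de z=-\frac2\eps\Big|\int G(y)w(x+\eps y)\de y\Big|^2\qquad\text{if }\int G=0.
\end{equation}
Integrating \eqref{eq:tri} and \eqref{eq:polar} against a weight, we obtain the following.

\begin{oss}\label{stm:closure}
Consider a sequence of maps $w$, of parameters $\eps$ and of nonnegative weights $\omega$ on $\T$ or on $\Rd$, and put $F(z;y)\coloneqq\int\omega(x)n_z(x+\eps y)\de x$. Assume that the functions $F(\cdot\,;0)$ are locally equibounded and that $F(z;y)-F(z;0)\to0$ locally uniformly. Then every local weak-$*$ limit of $F(\cdot\,;0)$ belongs to $\cF$.
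\end{oss}

\begin{lemma}\label{stm:levy}
Every $F\in\cF$ coincides a.e.\ with a continuous subadditive function of the form
\[
F(z)=F(0)+\int_{\Rd\setminus\{0\}}(1-\cos z\cdot\eta)\de\beta(\eta),\qquad\beta\ge0,\quad\int\min\{1,|\eta|^2\}\de\beta<+\infty.
\]
\end{lemma}

\begin{proof}
By linear growth, the second condition in \eqref{eq:cone} extends to Schwartz functions with zero mean. Testing it with combinations of translated Gaussians, we see that $F^s\coloneqq e^{s\Delta}F$ is a continuous, even, conditionally negative definite function. The L\'evy--Khintchine formula \cite{BF} represents $F^s$ in the stated form with a symmetric measure $\beta^s$; a quadratic term is excluded by linear growth. Away from the origin $\beta^s=-(2\pi)^{-d}\widehat{F^s}$, so $\beta^s=e^{-s|\eta|^2}\beta$ for a fixed measure $\beta\ge0$.

As $s\to0$, monotone convergence gives $\int(1-\cos z\cdot\eta)\de\beta\le C\br z$ for all $z$. This yields the integrability of $\beta$ and hence the continuity of the integral. Since $F^s\to F$ a.e., the formula follows. Subadditivity holds everywhere by continuity.
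\end{proof}

In accordance with \eqref{eq:S}, the stress of $F\in\cF$ is the matrix
\[
\mathsf S(F)\coloneqq c_0\int\big(2K(z)I+\nabla K(z)\otimes z\big)F(z)\de z.
\]
An integration by parts, together with \eqref{eq:phi} and its derivative in $\nu$, gives
\begin{equation}\label{eq:SA}
\mathsf S(|z\cdot\nu|)=A(\nu).
\end{equation}
This matrix annihilates $\nu$. We now prove the converse.

\begin{prop}[Flatness]\label{stm:flat}
If $F\in\cF$ and $\mathsf S(F)\xi=0$ for some $\xi\ne0$, then $F(z)=\theta|z\cdot\xi|$ for some $\theta\ge0$.
\end{prop}

\begin{proof}
Normalise $\phi(\xi)=1$ and let $v\coloneqq\nabla\phi(\xi)$, so that $v\cdot\xi=1$. By \textbf{C2}, for $\eta\ne0$,
\begin{equation}\label{eq:dual}
|\xi\cdot\nabla\phi(\eta)|\le1,\qquad|\eta\cdot v|\le\phi(\eta),
\end{equation}
and the second inequality is strict unless $\eta\in\R\xi$. We take the continuous representative of $F$ and we compare the quantities
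\[
I_0\coloneqq\frac{v\cdot\mathsf S(F)\xi}{c_0}=\int\big(2K+(z\cdot\xi)\,v\cdot\nabla K\big)F\de z,\qquad I_1\coloneqq\int_\R\big(2G(r)+rG'(r)\big)F(rv)\de r,
\]
where $G(r)\coloneqq(4\pi)^{-1/2}e^{-r^2/4}$. By Fubini's Theorem and subadditivity,
\begin{equation}\label{eq:I1}
I_1=2\int_0^\infty\!\!\int_0^\infty|G'(r+s)|\Big(F(rv)+F(sv)-F((r+s)v)\Big)\de r\de s\ge0.
\end{equation}

Write $s=\phi(\eta)$ and $a=|\eta\cdot v|$. The kernels in $I_0$ and $I_1$ both have integral $1$. Their integrals against $\cos z\cdot\eta$ and $\cos(rv\cdot\eta)$ are, respectively,
\[
e^{-s^2}\Big(1+2s(\eta\cdot v)\big(\xi\cdot\nabla\phi(\eta)\big)\Big)\qquad\text{and}\qquad e^{-a^2}(1+2a^2).
\]
Lemma \ref{stm:levy} and \eqref{eq:dual} therefore give
\begin{equation}\label{eq:I0}
I_0-I_1\ge\int\Big(e^{-a^2}(1+2a^2)-e^{-s^2}(1+2as)\Big)\de\beta(\eta).
\end{equation}
The derivative of $s\mapsto e^{-s^2}(1+2as)$ is $2e^{-s^2}(a-s-2as^2)$, which is negative for $s>a$. Thus the integrand in \eqref{eq:I0} is nonnegative, and it is positive outside $\R\xi$.

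Since $I_0=0$, the right-hand sides of \eqref{eq:I1} and \eqref{eq:I0} both vanish. From \eqref{eq:I0}, $\beta$ is concentrated on $\R\xi$, so that $F(z)=F((z\cdot\xi)v)$. From \eqref{eq:I1}, the continuous function $r\mapsto F(rv)$ is additive on $(0,+\infty)$, hence linear there.
\end{proof}

\begin{cor}\label{stm:rank}
There are $R\ge1$ and a compact convex set $\cK\supset\mathsf S(\cF_1)$ of matrices of rank at least $d-1$ with the following property. If $w$ is not a.e.\ constant and $\ell=R\eps$, then
\[
\frac{\rho_\ell*S(x)}{\rho_\ell*\bar n(x)}\in\cK\qquad\text{for every }x.
\]
\end{cor}

\begin{proof}
The set $\mathsf S(\cF_1)$ is compact and convex. By Proposition \ref{stm:flat}, the kernel of each of its elements has dimension at most one. The same holds in a small closed neighbourhood $\cK=\{\dist(\cdot,\mathsf S(\cF_1))\le\delta\}$.

Suppose that the conclusion fails along a sequence $R\to\infty$, at some points $x$, and consider the functions $z\mapsto\rho_\ell*n_z(x)/\rho_\ell*\bar n(x)$. A translation by $\eps y$ multiplies $\rho_\ell$ by a factor between $e^{-C|y|/R}$ and $e^{C|y|/R}$. By Lemma \ref{stm:avg}\ref{a1}, \eqref{eq:tri} and Remark \ref{stm:closure}, a subsequence converges to some $F\in\cF_1$. The contribution of large $z$ to \eqref{eq:S} is uniformly small by \eqref{eq:tail}. Hence the quotients in the statement converge to $\mathsf S(F)$, a contradiction.
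\end{proof}

\section{Convergence of the thresholding scheme}\label{sec:conv}

Let $w^l$ be the iterates of the scheme, and put $w^h(t)\coloneqq w^l$ for $t\in[lh,(l+1)h)$. We denote by $e^h(t)$ the energy density of $w^h(t)$. We can now state our main result.

\begin{thm}\label{stm:main}
Let $d\ge2$ and $N\ge2$, assume \textbf{C1} and \textbf{C2}, and let the initial datum $\chi^0$ be any Caccioppoli partition of $\T$. For every sequence $h\to0$ there are a subsequence and a multiphase $\phi$-Brakke flow $(\chi(t),\mu_t)$ starting from $\chi^0$ such that, for every $t\ge0$,
\[
w^h(t)\to\sum_ip_i\chi_i(t)\quad\text{in }L^1(\T)\qquad\text{and}\qquad e^h(t)\wto\mu_t.
\]
\end{thm}

When $\phi$ is the Euclidean norm and $\sigma_{ij}=1$ for $i\ne j$, the limit is an integral Brakke flow in the usual sense. Most of the work goes into the following statement about single steps. We omit the index of the sequence from the notation.

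\begin{thm}[Compactness for single steps]\label{stm:static}
Consider a sequence of steps with $\eps\to0$ and $\sup(E(w)+D)<+\infty$. There is a quantised interface $\gamma$ such that, along a subsequence,
\begin{equation}\label{eq:lim1}
n_z\wto|z\cdot\nu|\gamma\quad\text{for every }z,\qquad e\wto\phi(\nu)\gamma,\qquad S\wto A(\nu)\gamma,
\end{equation}
and, for all continuous vector fields $X$ and $Y$,
\begin{equation}\label{eq:lim2}
2\sqrt\pi\,\eps\,|\partial_Xu+Y\cdot\cD u|^2\wto\frac{\big(X\cdot\nu+\phi(\nu)\nabla\phi(\nu)\cdot Y\big)^2}{\phi(\nu)}\,\gamma.
\end{equation}
\end{thm}

\subsection{Density estimates: rectifiability of the limit}\label{ssec:dens}

If $m$ is a positive measure, $\sqrt s\,e^{s\Delta}m$ is a smoothed $(d-1)$-dimensional density ratio at scale $\sqrt s$. The next lemma says that, under a rank condition, this ratio can drop substantially only on a small part of the mass. As mentioned in the introduction, the use of the heat flow is inspired by \cite{DGPR}.

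\begin{lemma}\label{stm:heat}
Let $\cK$ be a compact convex set of matrices of rank at least $d-1$. Let $m>0$ and $\tau\colon\T\to\cK$ be smooth, and put
\[
m^s\coloneqq e^{s\Delta}m,\qquad\Lambda\coloneqq\int\Big(m+\frac{|\dv(m\tau)|^2}m\Big)\de x.
\]
Then, for $0<s_0<s_1\le1$ and $L\ge1$,
\begin{equation}\label{eq:heat}
\int_{\{\sqrt{s_1}\,m^{s_1}\le e^{-2L}\}}m^{s_1}\le\int_{\{\sqrt{s_0}\,m^{s_0}\le e^{-L}\}}m^{s_0}+\frac{C_\cK\Lambda}L.
\end{equation}
\end{lemma}

\begin{proof}
By convexity, $\tau^s\coloneqq e^{s\Delta}(m\tau)/m^s$ takes values in $\cK$. We drop the superscript $s$ and we put $b\coloneqq\nabla\log m$. From $\partial_s\tau=\Delta\tau+2\partial_b\tau$ we get
\[
\frac{\mathrm d}{\mathrm ds}\int m|\tau|^2=-2\int m|\nabla\tau|^2.
\]
Moreover $\tau b+\dv\tau=\dv(m\tau)/m$, and $\int|\dv(m\tau)|^2/m\le\Lambda$ for all $s$ by Jensen's inequality. Consequently
\begin{equation}\label{eq:fisher}
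\int_0^1\mathcal I(s)\de s\le C\Lambda,\qquad\text{where }\mathcal I(s)\coloneqq\int m\big(|\nabla\tau|^2+|\tau b|^2\big)\de x.
\end{equation}

Next we isolate the only direction in which $b$ is not controlled. Choose $\delta>0$ such that the second smallest eigenvalue of $\tau^{T}\tau$ is at least $4\delta$ on $\cK$, and let $\alpha$ be the smallest one. Where $\alpha<3\delta$, the eigenvalue $\alpha$ is simple; it depends smoothly on $\tau$, and so does, locally, a unit eigenvector. Multiply this eigenvector by $\psi(\alpha)$, where $\psi\colon\R\to[0,1]$ is smooth, $\psi=1$ on $[0,\delta]$ and $\psi=0$ on $[2\delta,+\infty)$. We obtain a field $\xi$, defined up to sign and locally smooth, such that
\begin{equation}\label{eq:xi}
|\xi|\le1,\qquad|\nabla\xi|\le C|\nabla\tau|,\qquad0\le|b|^2-(\xi\cdot b)^2\le C|\tau b|^2,\qquad|b\cdot\partial_\xi\xi|\le C|\tau b||\nabla\tau|.
\end{equation}
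To check the last two bounds, note that $|b|\le C|\tau b|$ where $\alpha\ge\delta$. Where $\alpha<\delta$, the field $\xi$ has unit length, $\partial_\xi\xi$ is orthogonal to it, and $|\tau b|$ controls the component of $b$ orthogonal to $\xi$.

The field $Z\coloneqq\xi\dv\xi-\partial_\xi\xi$ does not depend on the sign of $\xi$, so it is globally defined. Its divergence contains no second derivatives:
\begin{equation}\label{eq:null}
|\dv Z|=\big|(\dv\xi)^2-\tr(\nabla\xi\nabla\xi)\big|\le C|\nabla\tau|^2.
\end{equation}

Let $\Psi$ be smooth and nonincreasing, with $\Psi=1$ on $(-\infty,-2L]$, $\Psi=0$ on $[-L,+\infty)$ and $|\Psi'|+|\Psi''|\le C/L$. Put $U\coloneqq-\Psi'\ge0$, and evaluate these functions at $\lambda\coloneqq\log(\sqrt s\,m)$. Since $\nabla(mU)=m(U+U')b$, two integrations by parts and \eqref{eq:xi} give
\[
\begin{split}
\frac{\mathrm d}{\mathrm ds}\int m\Psi&=\int m(U+U')|b|^2-\frac1{2s}\int mU\\
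&\le\int\big(\xi\cdot\nabla(mU)\big)(\xi\cdot b)-\frac1{2s}\int mU+\frac CL\,\mathcal I\\
&=-\int mU\Big(\xi\cdot(\nabla^2\log m)\xi+\frac1{2s}\Big)-\int mU\,b\cdot\big(Z+2\partial_\xi\xi\big)+\frac CL\,\mathcal I.
\end{split}
\]
The function $m\,e^{|x|^2/4s}$ is a positive superposition of exponentials of affine functions, hence it is log-convex. Thus $\nabla^2\log m\ge-I/2s$, and the first term in the last line is nonpositive. The term containing $\partial_\xi\xi$ is at most $C\mathcal I/L$ by \eqref{eq:xi}.

Finally, let $\tilde U(\lambda)\coloneqq\int_0^\infty e^{-r}U(\lambda-r)\de r$. Then $0\le\tilde U\le C/L$ and $mUb=\nabla(m\tilde U)$. By \eqref{eq:null},
\[
-\int mU\,b\cdot Z=\int m\tilde U\dv Z\le\frac CL\,\mathcal I.
\]
We have proved that $\frac{\mathrm d}{\mathrm ds}\int m\Psi\le C\mathcal I/L$, and \eqref{eq:heat} follows from \eqref{eq:fisher}.
\end{proof}

\begin{prop}\label{stm:density}
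Under the assumptions of Theorem \ref{stm:static}, suppose that $\bar n\wto\bar\mu$. Then the upper $(d-1)$-density of $\bar\mu$ is positive $\bar\mu$-a.e.
\end{prop}

\begin{proof}
We may assume that no $w$ is a.e.\ constant. With $\ell=R\eps$ as in Corollary \ref{stm:rank}, let $m\coloneqq\rho_\ell*\bar n$ and $\tau\coloneqq\rho_\ell*S/m$. Testing \eqref{eq:force} with periodisations of translates of $\rho_\ell$ gives $|\dv(m\tau)|\le C\rho_\ell*f$. By the Cauchy--Schwarz inequality, \eqref{eq:tail} and \eqref{eq:rho}, we have $(\rho_\ell*f)^2\le Cm\,\rho_\ell*q$. Hence Lemma \ref{stm:heat} applies with $\Lambda\le C(E(w)+D)$.

We choose $s_0=\ell^2$ and we use the thresholding rule to estimate the right-hand side of \eqref{eq:heat}. Let $2r_0\coloneqq\min_{i\ne j}|p_i-p_j|$. On a ball where $\dist(Pw^-,\cP)<r_0$, the map $w$ is constant. So, if $\bar n(x)>0$, there is $y\in B(x,\eps)$ with $\dist(Pw^-(y),\cP)\ge r_0$. Since $|\nabla Pw^-|\le C/\eps$, on $B(y,c\eps)$ we have
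\[
\frac{r_0}2\le|w-Pw^-|\le|w-Pw|+h|QV|.
\]
By \eqref{eq:w-u}, it follows that $\int J(z)\big(n_z+\eps^2q(\cdot+\eps z)\big)\de z\ge c/\eps$ on that ball. Convolving with $\rho_\eps$ and using \eqref{eq:tail} and \eqref{eq:rho}, we find $c_1>0$ such that
\[
\rho_\eps*(\bar n+\eps^2q)\ge\frac{2c_1}\eps\qquad\text{on }\{\bar n>0\}.
\]
Let $\Omega\coloneqq\{\rho_\eps*\bar n\ge c_1/\eps\}$. As $\bar n\le C/\eps$, we have $\bar n\le C\eps^2\rho_\eps*q$ outside $\Omega$, and so $\int_{\T\setminus\Omega}\bar n\le C\eps^2D$. For $y\in\Omega$ and any $x$,
\[
\ell\,m(x)\ge c\,\rho\Big(\frac{x-y}\ell\Big)\,\ell\,m(y)\ge c\,\rho\Big(\frac{x-y}\ell\Big),
\]
because $R$ is fixed. Moreover $m^{s_0}$ is comparable with $m$, since $e^\Delta\rho$ is comparable with $\rho$. Altogether,
\[
\int_{\{\ell\,m^{s_0}\le e^{-L}\}}m^{s_0}\le C\eps^2D+CE(w)\int_{\{\rho\le Ce^{-L}\}}\rho(z)\de z.
\]

For fixed $s>0$, $m^s$ converges uniformly to $\bar\mu^s\coloneqq e^{s\Delta}\bar\mu$. Therefore \eqref{eq:heat} yields
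\begin{equation}\label{eq:tight}
\lim_{\delta\to0}\ \sup_{0<s\le1}\int_{\{\sqrt s\,\bar\mu^s<\delta\}}\bar\mu^s\de x=0.
\end{equation}
If $G$ is the heat kernel at time $1$, the integral in \eqref{eq:tight} is the $(\bar\mu\otimes G\de y)$-measure of the set of pairs $(x,y)$ with $\sqrt s\,\bar\mu^s(x+\sqrt s\,y)<\delta$. When the $(d-1)$-density of $\bar\mu$ at $x$ is zero, $\sqrt s\,\bar\mu^s(x+\sqrt s\,y)\to0$ as $s\to0$, for every $y$. By Fatou's Lemma and \eqref{eq:tight}, these points $x$ form a $\bar\mu$-null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stm:static}, except for quantisation]
By \eqref{eq:tri}, as in Lemma \ref{stm:avg}, we have $\int\zeta n_z\le C\br z\int\zeta\bar n+o(1)$ for smooth $\zeta\ge0$, locally uniformly in $z$. Hence, along a subsequence,
\[
\bar n\wto\bar\mu,\qquad n_z(x)\de x\de z\wto F_x(z)\de\bar\mu(x)\de z,\qquad0\le F_x(z)\le C\br z.
\]
Remark \ref{stm:closure} shows that $\int\zeta F_x\de\bar\mu\in\cF$ for all such $\zeta$. Since $\cF$ is defined by countably many linear inequalities, $F_x\in\cF_1$ for $\bar\mu$-a.e.\ $x$. By Lemma \ref{stm:avg}\ref{a2} and \eqref{eq:decay}, $S\wto\mathsf S(F_x)\bar\mu$, and by \eqref{eq:force} the divergence of this limit is a finite measure.

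Corollary \ref{stm:rank}, Proposition \ref{stm:density} and Theorem \ref{stm:adhr} now imply that $\bar\mu\ll\Hd\llcorner M$ for a countably rectifiable set $M$, with normal $\nu$. Lemma \ref{stm:tangent}, applied to each row, gives $\mathsf S(F_x)\nu(x)=0$. By Proposition \ref{stm:flat},
\[
F_x(z)\bar\mu=|z\cdot\nu|\gamma,\qquad\gamma=\theta\,\Hd\llcorner M,
\]
where $\gamma$ is a constant multiple of $\bar\mu$. To get convergence for a fixed $z$, average the inequality
\begin{equation}\label{eq:fixedz}
|n_{z+y}-n_z|\le n_y(\cdot+\eps z)
\end{equation}
over $y\in B(0,\delta)$, pass to the limit, and let $\delta\to0$. The rest of \eqref{eq:lim1} follows from Lemma \ref{stm:avg}\ref{a3}, \eqref{eq:phi} and \eqref{eq:SA}.

We turn to \eqref{eq:lim2}. If $G\in C_c(\Rd)$ has zero mean, \eqref{eq:polar} and the identity $\pi|a|=\int_\R(1-\cos ar)r^{-2}\de r$ give
\begin{equation}\label{eq:quad}
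\frac1\eps|G_\eps*w|^2\wto\Big(\frac1{2\pi}\int_\R\frac{|\widehat G(r\nu)|^2}{r^2}\de r\Big)\gamma.
\end{equation}
By Minkowski's inequality and Lemma \ref{stm:avg}\ref{a2}, both $\eps^{-1/2}\|G_\eps*w\|_{L^2}$ and $\|\widehat G(r\nu)/r\|_{L^2(\R)}$ are bounded by $C\int|G|\br z^{1/2}\de z$. Thus \eqref{eq:quad} extends to every $G$ with zero mean for which this integral is finite. For constant vectors $X,Y$, by \eqref{eq:decay} we may take $G=X\cdot\nabla k+Y\cdot\kappa$. Then
\[
\widehat G(r\nu)=ir\big(X\cdot\nu+\phi(\nu)\nabla\phi(\nu)\cdot Y\big)e^{-r^2\phi(\nu)^2/2},
\]
and \eqref{eq:quad} becomes \eqref{eq:lim2}. Variable coefficients are recovered by polarisation.
\end{proof}

\subsection{Blow-up: quantisation of the multiplicity}\label{ssec:quant}

It remains to show that $\theta\in\cS$. We prove that the interaction carried by most normal lines is close to $\cS$, and then that it hardly depends on the line. The second half is the argument behind Allard's constancy lemma \cite{All}, which was used in a similar way for energy concentration by Lin \cite{Lin}.

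\begin{proof}[End of the proof of Theorem \ref{stm:static}]
\emph{Blow-up.} We may assume that $f\wto\bar f$. At $\gamma$-a.e.\ $x_0$, the measure $\gamma$ has an approximate tangent plane with multiplicity $\theta_0=\theta(x_0)\in(0,+\infty)$, the map $\nu\otimes\nu$ is approximately continuous, and $\bar f(B(x_0,r))=O(r^{d-1})$. Fix such a point and orthonormal coordinates $x=(x',x_d)$ with $\nu(x_0)=e_d$.

Replace $w$ by $w(x_0+r\,\cdot)$ and $\eps$ by $\eps/r$. After composition with this dilation, $n_z$ and $S$ are multiplied by $r$. The first inequality in \eqref{eq:force} remains true, for fields supported in a fixed ball, if $f$ is multiplied by $r^2$. Notice also that $r\,\rho_r*\gamma(x_0)$ stays bounded as $r\to0$. A diagonal argument and \eqref{eq:fixedz} thus produce a sequence of maps on $\Rd$, for which we keep the same notation, such that $\eps\to0$ and
\begin{equation}\label{eq:blow}
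n_z\wto\theta_0|z_d|\,\Hd\llcorner\{x_d=0\}\ \text{ for all }z,\qquad f\to0\ \text{ in }L^1_{\rm loc},\qquad\rho*\bar n(0)\le C.
\end{equation}

We write $\approx$ between two sequences whose difference tends to zero in $L^1_{\rm loc}$. For $a,b\in\R$, set $n^b_a\coloneqq n_{ae_d}(\cdot+\eps be_d)$. Nonnegative functions that converge weakly to zero do so in $L^1_{\rm loc}$. Hence \eqref{eq:tri} and \eqref{eq:blow} give
\begin{equation}\label{eq:add}
n_z(\cdot+\eps y)\approx n_{z_d}^{y_d},\qquad n^b_{a+a'}\approx n^b_a+n^{a+b}_{a'}\quad\text{for }a,a'>0.
\end{equation}
Indeed, the first difference is bounded by two interactions with horizontal increments, and the second one has a sign.

Let $[G](x')\coloneqq\int_{-1}^1G(x',x_d)\de x_d$ and $v\coloneqq[n^0_1]$, so that $v\wto\theta_0$ on $\R^{d-1}$. No mass accumulates near $\{|x_d|=1\}$, so $[n^b_a]\approx[n^0_a]$. By \eqref{eq:add}, $[n^0_a]\approx av$ for rational $a>0$. This extends to all $a>0$, because the limit mass of $n_a^0$ is proportional to $a$. Using the second relation in \eqref{eq:tri} when $z_d<0$, we conclude that
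\[
[n_z(\cdot+\eps y)]\approx|z_d|\,v\qquad\text{for all }y,z.
\]
We insert this in \eqref{eq:S}. For bounded $z$ we use dominated convergence, and for large $z$ we use \eqref{eq:tail} with $\ell=1$. In view of \eqref{eq:SA}, the result is
\begin{equation}\label{eq:Sproj}
[S]\approx v\,A(e_d),\qquad S\to0\ \text{ in }L^1_{\rm loc}(\{x_d\ne0\}).
\end{equation}

\emph{The function $v$ is close to $\cS$.} Consider the Riemann sums
\[
\{G\}(x',s)\coloneqq\eps\sum_{l\in\mathbb Z,\ \eps|s+l|<1}G\big(x',\eps(s+l)\big).
\]
They are $1$-periodic in $s$, with mean $[G]$, and $G\approx0$ implies $\{G\}\approx0$. Also $\{n^b_a\}(x',s)\approx\{n^0_a\}(x',s+b)$, because the two sums differ only by terms near $\{|x_d|=1\}$.

The function $W\coloneqq\{n^0_1\}$ takes values in $\cS$. For fixed $a\in(0,1)$, \eqref{eq:add} and periodicity give
\[
W(\cdot,\cdot+a)\approx\{n^a_1\}\approx\{n^a_{1-a}\}+\{n^1_a\}\approx\{n^a_{1-a}\}+\{n^0_a\}\approx W.
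\]
Integrating in $a$, by dominated convergence we get $v\approx W$. Therefore $\dist(v,\cS)\to0$ in $L^1_{\rm loc}$.

\emph{The function $v$ is close to $\theta_0$.} Let $B'$ be the unit ball of $\R^{d-1}$ and $Y\in C_c^\infty(B';\R^{d-1})$. Test \eqref{eq:force} with $X=\psi(x_d)(Y(x'),0)$, where $\psi\in C^\infty_c(\R)$ equals $1$ on $[-1,1]$. The first $d-1$ rows of $A(e_d)$ are those of $\phi(e_d)I$. So \eqref{eq:blow} and \eqref{eq:Sproj} yield, uniformly in $Y$,
\[
\Big|\int_{B'}v\dv Y\Big|\le o(1)\|\nabla Y\|_\infty.
\]
By the Hahn--Banach Theorem, $\Delta v=\dv\dv\Xi$ in $B'$, for matrix-valued measures $\Xi$ on $B'$ whose masses tend to zero. We mollify at vanishing scales, so small that $v$ changes by $o(1)$ in $L^1(B')$. Thus we may assume that $\Xi$ is smooth and compactly supported, the equation being valid in $\frac12B'$.

The singular integral $v_1\coloneqq\Delta^{-1}\dv\dv\Xi$ tends to zero in distributions. By the weak $L^1$ estimate of Calder\'on and Zygmund, it also tends to zero in measure. The functions $v-v_1$ are harmonic in $\frac12B'$ and converge to $\theta_0$ in distributions, hence locally uniformly. It follows that $v\to\theta_0$ in measure on $\frac12B'$. As $\cS$ is closed, $\theta_0\in\cS$.
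\end{proof}

\subsection{Compactness in time: Brakke's inequality and the motion of the phases}\label{ssec:time}

\begin{proof}[Proof of Theorem \ref{stm:main}]
For $t\in[lh,(l+1)h)$, the symbols $u$, $e$, $n_z$ and $S$ refer to $w^l$. The symbols $V$, $q$ and $D$ refer to the step $(w^{l-1},w^l)$ and vanish if $l=0$, while $g$ refers to the step $(w^l,w^{l+1})$. By \eqref{eq:slice}, $E_0\coloneqq\sup_hE(w^0)$ is finite, and \eqref{eq:diss} gives
\begin{equation}\label{eq:apriori}
\sup_tE(w^h(t))\le E_0,\qquad\int_0^\infty\!\!\int(q+g)\de x\de t\le4E_0.
\end{equation}

\emph{Convergence of the partitions.} We argue as in \cite{LO1}. Put $\hat n\coloneqq\int Jn_z\de z$. Since $\cP$ is finite, \eqref{eq:w-u} and the Cauchy--Schwarz inequality show that, for $j\in\mathbb N$ and $t\in h\mathbb N$,
\begin{equation}\label{eq:time}
\begin{split}
|w^h(t+jh)-w^h(t)|&\le C\eps\big(\hat n(t)+\hat n(t+jh)\big)+C|u(t+jh)-u(t)|^2\\
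&\le C\eps\big(\hat n(t)+\hat n(t+jh)\big)+Cj\eps\int_{t+h}^{t+(j+1)h}q\de t'.
\end{split}
\end{equation}
Divide $l$ consecutive steps into at most $\lceil\sqrt l\,\rceil$ blocks of at most $\lceil\sqrt l\,\rceil$ steps, and apply \eqref{eq:time} to each block. Together with Lemma \ref{stm:avg}\ref{a2}, this gives
\[
\|w^h(\cdot+y,t')-w^h(\cdot,t)\|_{L^1}\le CE_0\big(|y|+\sqrt{|t'-t|}+\eps\big).
\]
Along a subsequence, $w^h(t)\to w(t)=\sum p_i\chi_i(t)$ in $L^1$ for all $t$. The limit is $\frac12$-H\"older continuous in $L^1$ and bounded in $\mathrm{BV}(\T)$.

\emph{Convergence of the measures.} By \eqref{eq:bal}, \eqref{eq:apriori} and Lemma \ref{stm:avg}\ref{a2}, for each trigonometric polynomial $\zeta$ the functions $t\mapsto\int\zeta e^h(t)$ have locally equibounded variation. The $L^1$ norms of $e^h(t)$ are bounded. Helly's Theorem provides a subsequence such that $e^h(t)\wto\mu_t$ for all $t\ge0$, where for the moment $\mu_t$ is a signed measure. Property \ref{f1} of Definition \ref{dfn:flow} follows from \eqref{eq:slice}, \eqref{eq:phi} and Lemma \ref{stm:avg}\ref{a3}.

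By Fatou's Lemma, $\liminf_hD(t)<+\infty$ for a.e.\ $t>0$. For such $t$, Theorem \ref{stm:static} shows that $\mu_t=\phi(\nu)\gamma_t$ with $\gamma_t$ a quantised interface. The measure $\mu_t$ determines $\pm\nu$, hence $\gamma_t$. Therefore \eqref{eq:lim1} and \eqref{eq:lim2} hold, with the same limit, along \emph{every} subsequence on which $D(t)$ is bounded. Selecting the indices for which $D(t)\le\liminf_hD(t)+1$, we see that these limits are measurable in $t$. By \eqref{eq:apriori}, the set $\{t:D(t)>L\}$ has measure at most $4E_0/L$, and all the quantities involved have bounded mass. Dominated convergence on $\{D\le L\}$, followed by $L\to\infty$, shows that
\begin{equation}\label{eq:st}
\text{\eqref{eq:lim1} and \eqref{eq:lim2} hold in space-time, with $\gamma_t\de t$ in place of $\gamma$.}
\end{equation}

Let $X\in C_c^\infty(\T\times(0,+\infty);\Rd)$. From \eqref{eq:EL} and \eqref{eq:st},
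\[
\Big|\iint A(\nu):\nabla X\de\gamma_t\de t\Big|^2\le4E_0\iint\frac{(X\cdot\nu)^2}{\phi(\nu)}\de\gamma_t\de t.
\]
The Riesz Theorem gives a normal field $H\in L^2(\gamma_t\de t)$ such that \eqref{eq:H} holds for a.e.\ $t$.

To complete the proof of \ref{f2}, fix $z$, a smooth $\zeta\ge0$ and $r>0$, and let $j\coloneqq\lfloor r/\eps\rfloor$. By \eqref{eq:tri},
\[
\frac1{j\eps}\int\zeta\,|w^h(\cdot+j\eps z,t)-w^h(\cdot,t)|^2\le\int\zeta\,n_z(t)+C_{\zeta,z}\,r.
\]
Let $h\to0$ along a subsequence on which $D(t)$ is bounded, and then let $r\to0$. By \eqref{eq:slice}, we get $\sum_{i<j}\sigma_{ij}|z\cdot\nu_{ij}|\Hd\llcorner\Sigma_{ij}(t)\le|z\cdot\nu|\gamma_t$. It remains to average over $|z|=1$.

\emph{Brakke's inequality.} Put $\mu\coloneqq\mu_t\de t$. Along a further subsequence, $q\wto\bar q$ and $g\wto\bar g$ on $\T\times(0,+\infty)$. Let $O$ be an open set and $X\in C^\infty_c(O;\Rd)$. By \eqref{eq:lowq}, \eqref{eq:lowg} and \eqref{eq:st},
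\[
\min\{\bar q(O),\bar g(O)\}\ge\iint\Big(2H\cdot X-\frac{(X\cdot\nu)^2}{\phi(\nu)}\Big)\de\gamma_t\de t.
\]
We let $X$ tend to $\phi(\nu)H$ in $L^2(\mu\llcorner O)$. By outer regularity,
\begin{equation}\label{eq:lsc}
\bar q\ge|H|^2\mu,\qquad\bar g\ge|H|^2\mu.
\end{equation}

Using Fej\'er means, we may suppose that the test function $\zeta\ge0$ in \eqref{eq:brakke} is a trigonometric polynomial in $x$, with $C^1$ coefficients in $t$. For $X\in C_c^\infty(\T\times(t_1,t_2);\Rd)$, write $\nabla\zeta\cdot\cD u=\partial_Xu+(\nabla\zeta\cdot\cD u-\partial_Xu)$. Then \eqref{eq:EL}, \eqref{eq:apriori} and \eqref{eq:st} give
\begin{multline*}
\limsup_{h\to0}\Big|2\sqrt\pi\,\eps\int_{t_1}^{t_2}\!\!\int V\cdot(\nabla\zeta\cdot\cD u)\de x\de t+\iint H\cdot X\de\gamma_t\de t\Big|^2\\
\le4E_0\int_{t_1}^{t_2}\!\!\int\frac{\big(\phi(\nu)\nabla\phi(\nu)\cdot\nabla\zeta-X\cdot\nu\big)^2}{\phi(\nu)}\de\gamma_t\de t.
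\end{multline*}
Letting $X$ tend to $\phi(\nu)(\nabla\phi(\nu)\cdot\nabla\zeta)\nu$ in $L^2$, we obtain
\begin{equation}\label{eq:transport}
-2\sqrt\pi\,\eps\int_{t_1}^{t_2}\!\!\int V\cdot(\nabla\zeta\cdot\cD u)\de x\de t\to\int_{t_1}^{t_2}\!\!\int(H\cdot\nu)\nabla\phi(\nu)\cdot\nabla\zeta\de\mu_t\de t.
\end{equation}
Now apply \eqref{eq:bal} to the step $(w^{l-1},w^l)$ and to $\zeta(\cdot,lh)$, multiply by $h$, and sum by parts over $t_1<lh\le t_2$. The errors add up to $O(\eps^{1/4})$ by \eqref{eq:apriori}. In view of \eqref{eq:lsc} and \eqref{eq:transport}, the limit $h\to0$ gives \eqref{eq:brakke}. Since $\mu_t\ge0$ for a.e.\ $t$, letting $t_2$ decrease to $t_1$ through such times shows that $\mu_{t_1}\ge0$ for every $t_1$.

\emph{Motion of the phases.} Fix $\alpha>0$ and take $j=\lceil\alpha/\eps\rceil$ in \eqref{eq:time}. Dividing by $jh$ and passing to the limit, we find
\[
|\partial_tw|\le C\big(\alpha^{-1}\mu+\alpha\bar q\big).
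\]
Since $\alpha$ is arbitrary, $|\partial_tw|\ll\mu$. By \ref{f2}, also $|\nabla w|\le C\mu$. Hence $\chi_i\in\mathrm{BV}_{\rm loc}$ and $\mathscr H^d\llcorner\Gamma_i\ll\mu$, where $\Gamma_i$ is the space-time reduced boundary of the phase $i$.

We conclude with an argument from \cite{MR,ST}. Let $Z\coloneqq\big((H\cdot\nu)\nabla\phi(\nu),1\big)$. By \eqref{eq:brakke}, $\int Z\cdot\nabla_{x,t}\zeta\de\mu\ge0$ for all nonnegative $\zeta$ with compact support in $\T\times(0,+\infty)$. So the space-time divergence of $Z\mu$ is a Radon measure. The density of $\mu$ with respect to $\mathscr H^d\llcorner\Gamma_i$ is a.e.\ positive, and Lemma \ref{stm:tangent} shows that $Z$ is tangent to $\Gamma_i$. This means that
\[
\partial_t\chi_i+(H\cdot\nu)\nabla\phi(\nu)\cdot\nabla\chi_i=0.
\]
By \ref{f2}, $\nabla\chi_i$ is parallel to $\nu$. As $\nabla\phi(\nu)\cdot\nu=\phi(\nu)$, we have obtained \ref{f4}.
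\end{proof}

\begin{oss}[Outlook]
Theorem \ref{stm:main} does not assert that the limit is unique, nor that equality holds in $\gamma_t\ge\sum_{i<j}\sigma_{ij}\Hd\llcorner\Sigma_{ij}(t)$. Equality for a.e.\ $t$ is equivalent to the hypothesis made in \cite{LO1,LO2}. Our result describes the only way in which that hypothesis can fail: the excess energy is carried by additional rectifiable sheets, and the resulting interface has quantised multiplicity and still obeys \eqref{eq:brakke}.

Strict convexity enters only through the equality case in \eqref{eq:dual}. Crystalline norms, and anisotropies that depend on the pair of phases, would require among other things a replacement for Proposition \ref{stm:flat}.
\end{oss}

\addcontentsline{toc}{section}{\refname}
\end{document}
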